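\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1}.\ }{$\square$\medskip}
\newcommand{\NB}{\mathfrak B}
\newcommand{\CC}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\BiGal}{BiGal}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title{\textbf{\textsc{galois and bigalois objects over bosonizations of nichols algebras}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

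\begin{document}
\maketitle

\begin{abstract}
Let $V$ be any finite-dimensional Yetter--Drinfeld module over a finite group $G$, in characteristic zero. We determine the Galois objects and the biGalois group of $\NB(V)\#kG$ in terms of the second cohomology of $G$ and the invariant linear forms on the minimal relations of the Nichols algebra $\NB(V)$. No assumption is made on the braiding or on the dimension of $\NB(V)$. The main point is that every Hochschild $2$-cocycle integrates to a Hopf $2$-cocycle, which we deduce from the purity of intersection cohomology.
\end{abstract}

\section*{Introduction}

The Galois objects over a Hopf algebra are the fibre functors on its comodules, and its biGalois group consists of the tensor autoequivalences of that category. Bichon \cite{Bi} computed both for the monomial non semisimple Hopf algebras, which are the finite-dimensional liftings of Nichols algebras of one-dimensional Yetter--Drinfeld modules. We compute them for the bosonization $A=\NB(V)\#kG$ of an arbitrary finite-dimensional Yetter--Drinfeld module over an arbitrary finite group. We obtain
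$$\Gal(A)\cong\coprod_{[\sigma]\in H^2(G,\dot k)}H^2(\NB(V_\sigma),k)^G/\widehat G,
\qquad \BiGal(A)\cong\Gamma(V)\ltimes U(V).$$
Here $V_\sigma$ is the twist of $V$ by $\sigma$, the group $\Gamma(V)$ is defined by linear algebra, and $U(V)$ is pro-unipotent, with Lie algebra the part of $G$-degree $1$ of $H^2(\NB(V),k)^G$. The same formulas hold for every lifting of $V$ when no minimal relation has the Yetter--Drinfeld type of a generator, because we show that all liftings are then cocycle deformations of $A$.

Masuoka \cite{Mas} compared non-abelian and Hochschild second cohomology for a class of Hopf algebras of diagonal type containing the quantized enveloping algebras; see also \cite{Gr}. The strategy of \cite{AAGMV} attaches a candidate Galois object to each admissible choice of parameters for the relations, but leaves open whether this candidate is non-zero. Angiono and Garc\'ia Iglesias \cite{AG} proved that it is non-zero for all finite-dimensional Nichols algebras of diagonal type, by a case by case study of Heckenberger's list. Beyond diagonal type, particular families were treated, for instance in \cite{GM,Me,ALS}. Exponentiating a Hochschild cocycle sometimes suffices \cite{GM}, but not always \cite{GS}. For biGalois groups, the case of small quantum groups was studied in \cite{DEN}. To our knowledge, no result valid for all $V$ was available. Our proof uses neither a classification nor a presentation of $\NB(V)$.

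The proof combines several known ideas. Kapranov and Schechtman \cite{KS} identified Nichols algebras with intersection cohomology sheaves, and Ma \cite{Ma} carried the weight filtration across their equivalence. From weights we derive a property of simple Yetter--Drinfeld modules modelled on the Jantzen conjecture \cite{BB} and on abstract Kazhdan--Lusztig theory \cite{CPS}. Together with the cyclic operator of Connes and Moscovici \cite{CM}, it shows that cohomology does not drop under twisting. This step is inspired by the relation between that operator and the Gerstenhaber bracket \cite{Men}. The obstructions then vanish by the $T^1$-lifting argument of Ran and Kawamata \cite{Ka}.

We do not obtain an unconditional statement for all finite-dimensional pointed Hopf algebras. It would follow from two assertions that we do not prove: the Andruskiewitsch--Schneider conjecture on generation in degree one, and the hypothesis of Theorem \ref{lift} for all finite-dimensional Nichols algebras. Both are known over abelian groups.

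Section 1 collects notation and a homotopy formula. Galois objects are described in Section 2 and biGalois groups in Section 3. Section 4 deals with liftings and examples, and recovers the results of \cite{Bi}.

\medskip

The base field $k$ has characteristic zero and is otherwise arbitrary, and $\dot k$ is its multiplicative group. We use Sweedler's notation.

\section{Preliminaries}

\subsection{Nichols algebras and their relations}

A general reference is \cite{HS}. Let $G$ be a finite group of order $e$, let $\widehat G=\Hom(G,\dot k)$, and let $V=\bigoplus_gV_g$ be a finite-dimensional Yetter--Drinfeld module over $kG$. Write $\NB(V)=T(V)/I$ and
$$A=\NB(V)\#kG=\bigoplus_{n\geq0}A_n,\qquad \Delta(v)=v\ot1+g\ot v\quad(v\in V_g).$$
This Hopf algebra is coradically graded and is generated by $A_0\oplus A_1$. Its antipode satisfies $S^{2e}=\id$.

The space of \textbf{minimal relations} $\Rel(V)=I/(VI+IV)$ is a graded Yetter--Drinfeld module living in degrees $\geq2$. We put
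$$\Lambda(V)=\Hom_G(\Rel(V),k)=\prod_{n\geq2}\Lambda_n(V).$$
A character $\chi\in\widehat G$ acts by $(\chi\lambda)(r)=\chi(g)\lambda(r)$ for $r$ of $G$-degree $g$. Let $\Lambda^c(V)\subset\Lambda(V)$ consist of the forms vanishing in all $G$-degrees $g\neq1$.

Since $\Rel(V)={\rm Tor}_2^{\NB(V)}(k,k)$ and $kG$ is semisimple, we have
$$H^2(A,k)\cong H^2(\NB(V),k)^G\cong\Lambda(V).$$
A Hochschild cocycle $\alpha$ supported in degree $n$ corresponds to the form $\lambda(r)=\sum\alpha(v_i,w_i)$, where $r=\sum v_iw_i\in I_n$ with $v_i\in V$ and $w_i\in V^{\ot(n-1)}$. Put
$$\mu_\alpha(a,b)=\alpha(a_{(1)},b_{(1)})a_{(2)}b_{(2)}-a_{(1)}b_{(1)}\alpha(a_{(2)},b_{(2)}).$$
If $r$ has $G$-degree $g$, then only the extreme terms of the coproducts contribute, and
\begin{equation}\label{mu}
\sum\mu_\alpha(v_i,w_i)=\lambda(r)(1-g).
\end{equation}

For $\sigma\in Z^2(G,\dot k)$, let $V_\sigma$ be the $G$-graded space $V$ with the action
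$$h\cdot_\sigma v=\sigma(h,g)\,\sigma(hgh^{-1},h)^{-1}\,h\cdot v\qquad(v\in V_g).$$
The cocycle deformation of $A$ by $\sigma$ is $\NB(V_\sigma)\#kG$; see \cite{Mas}.

\subsection{Galois objects and twists}

Let $H=\bigoplus A_n^*$ be the graded dual of $A$. Then $H=B\#K$, where $K=k^G$ and $B$ is a Nichols algebra in the semisimple braided category $\mathcal C$ of finite-dimensional Yetter--Drinfeld modules over $K$. Since $A$ is generated in degrees $\leq1$, transposition gives:
\begin{equation}\label{gen}
\text{$H$ has no non-zero primitive element or coderivation of degree $\geq2$.}
\end{equation}

We write $\widehat H{}^{\ot p}=(A^{\ot p})^*$ for the completed tensor powers. A Hopf $2$-cocycle on $A$ is the same as a \textbf{twist}, that is, an invertible counital element $F=\sum F_n\in\widehat H{}^{\ot2}$ such that
\begin{equation}\label{tw}
(F\ot1)(\Delta\ot\id)(F)=(1\ot F)(\id\ot\Delta)(F).
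\end{equation}
The coproduct $\Delta_F=F\Delta(-)F^{-1}$ is dual to the product of the cocycle deformation $A^F$. Invertible elements $u\in\widehat H$ with $u(1)=1$ act on twists by the \textbf{gauge transformations} $F^u=(u\ot u)F\Delta(u)^{-1}$.

As $A$ is pointed, its Galois objects are cleft \cite{Gu}, so $\Gal(A)$ is the set of gauge classes of twists. The left Hopf algebra of the Galois object attached to $F$ is $A^F$, and $A$ and $A^F$ have the same $\Gal$ and $\BiGal$ \cite{Sc}.

\subsection{Cohomological preliminaries}

A Yetter--Drinfeld module over $H$ has a left action and a left coaction $\delta(y)=y_{(-1)}\ot y_{(0)}$, with
$$\delta(hy)=h_{(1)}y_{(-1)}S(h_{(3)})\ot h_{(2)}y_{(0)}.$$
Ours will be $\mathbb Z$-graded and bounded below, with finite-dimensional components. A vector $y\in Y$ is \textbf{singular} if $\delta(y)\in K\ot Y$.

For $M\in\mathcal C$ and $b\in\mathbb Z$, there is a unique module $L(M,b)$ which is generated by a component $M$ of degree $b$ and has no singular vector outside $M$. It is the quotient of the Verma module $B\ot M$ by its largest graded submodule meeting $M$ trivially. It is additive in $M$, and $L(k,b)$ is the trivial module placed in degree $b$.

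Let $C^p(Y)=H^{\ot p}\ot Y$ be the cobar complex of $Y$. In low degrees,
$$dy=1\ot y-\delta(y),\qquad d(a\ot y)=1\ot a\ot y-\Delta(a)\ot y+a\ot\delta(y).$$
Its cohomology $H^p(Y)$ is the space of $K$-coinvariants in $\Cotor_B^p(k,Y)$, which is a graded object of $\mathcal C$. For trivial coefficients, $H^1(k)$ is the space of primitive elements and $H^2(k)=\bigoplus_n\Lambda_n(V)$.

The next lemma holds for any Hopf algebra over a commutative ring and any Yetter--Drinfeld module. It is the low degree part of the paracyclic formalism of \cite{CM}. Write $h\cdot(b\ot y)=h_{(1)}b\ot h_{(2)}y$, and define
\begin{gather*}
\theta(y)=S(y_{(-1)})y_{(0)},\qquad \tau(a\ot y)=S(a)\cdot\delta(y),\\
\beta_1(a\ot y)=S(a)y,\qquad \beta_2(a\ot b\ot y)=(1-\tau)\bigl(S(a)\cdot(b\ot y)\bigr).
\end{gather*}
Let $\Theta=\theta$ on $C^0$ and $\Theta=S^2\ot\theta$ on $C^1$. All these maps are natural in $Y$.

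\begin{lemm}\label{hom}
i) We have $\theta(hy)=S^2(h)\theta(y)$, and $\tau(h\cdot c)=\tau(c)(S(h)\ot1)$ for $c\in C^1$.

\noindent ii) We have $\beta_1d=1-\Theta$ on $C^0$ and $\beta_2d+d\beta_1=1-\Theta$ on $C^1$. Consequently $\Theta d=d\Theta$, that is, $\delta\theta=(S^2\ot\theta)\delta$.

\noindent iii) If $c\in C^1$ is a cocycle, then $c+\tau c=1\ot\beta_1c$.
\end{lemm}

\begin{proof}
The first formula follows directly from the Yetter--Drinfeld condition. That condition also gives $S(h_{(1)})\cdot\delta(h_{(2)}y)=\delta(y)(S(h)\ot1)$, whence the second formula. Since $\tau\delta(y)=1\ot\theta(y)$, we get
$$\tau^2(a\ot y)=\tau\delta(y)\,(S^2(a)\ot1)=\Theta(a\ot y).$$
The identity $\beta_1d=1-\Theta$ is immediate. Put $s(a\ot b\ot y)=S(a)\cdot(b\ot y)$. The formula for $d$ gives $sdc=c-1\ot\beta_1c+\tau c$, which proves iii). Apply $1-\tau$ and use $(1-\tau)(1\ot y)=dy$. We obtain $\beta_2d=1-\tau^2-d\beta_1$.
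\end{proof}

\section{Description of Galois objects}

Here is the main result of this section.

\begin{theo}\label{gal}
Let $V$ be a finite-dimensional Yetter--Drinfeld module over a finite group $G$, and let $A=\NB(V)\#kG$. There is a bijection
$$\Gal(A)\cong\coprod_{[\sigma]\in H^2(G,\dot k)}\Lambda(V_\sigma)/\widehat G.$$
\end{theo}

Until Corollary \ref{ext} we take $k=\CC$. Geometry enters only through the following proposition.

\begin{prop}\label{pure}
For $Y=L(M,b)$ there is an exact sequence
$$0\to Y\to N\to Y'\to0$$
of graded Yetter--Drinfeld modules with these properties.

\noindent a) The singular vectors of $N$ are the elements of $M$.

\noindent b) $Y'$ is a direct sum of modules $L(M',b')$ with $b'>b$.

\noindent c) The map $\Cotor^p_B(k,Y)\to\Cotor^p_B(k,N)$ is zero for all $p\geq1$.
\end{prop}

We first recall \cite[Theorems 3.3.1 and 3.3.3]{KS}. Let $\mathcal V$ be a braided abelian category with exact tensor product. There is an equivalence $R\mapsto(\cK_n(R))_{n\geq0}$ between connected graded bialgebras in $\mathcal V$ and factorizable systems of $\mathcal V$-valued perverse sheaves on the spaces $\Sym^n(\CC)$, constructible for the stratification by multiplicities. Factorizable means equipped with coherent isomorphisms $\cK_{m+n}\cong\cK_m\boxtimes\cK_n$ over $\Sym^m(U)\times\Sym^n(U')$, for disjoint discs $U$ and $U'$. If $i$ is the inclusion of the origin, then, naturally in $R$,
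$$H^p(i^!\cK_n(R))=\Cotor^p_R(k,k)_n,\qquad H^{-p}(i^*\cK_n(R))={\rm Tor}_p^R(k,k)_n.$$
For $Q\in\mathcal V$, the braid group action on $Q^{\ot n}$ defines a local system on the open stratum. The shuffle algebra of $Q$ corresponds to its direct image $Rj_*$, and the Nichols algebra of $Q$ to its intermediate extension, both shifted by $[n]$.

\medskip

\begin{proof}[Proof of Proposition \ref{pure}]
After shifting the grading we may assume $b=1$.

\emph{Step 1: modules as sheaves.} Let $\mathcal V$ be the category of formal sums $P\oplus Q\epsilon$ with $P,Q\in\mathcal C$ and $\epsilon^2=0$. A connected graded bialgebra $B\oplus X\epsilon$ in $\mathcal V$ is the same as a Hopf bimodule $X$ over $B$ living in positive degrees. By \cite{BD}, taking right coinvariants identifies these with the Yetter--Drinfeld modules $Z$ over $H$ living in positive degrees, and $X\cong Z\ot B$.

The $\epsilon$-part of the cobar complex of $B\oplus X\epsilon$ is the two-sided cobar complex of $X$, shifted by one, and $X$ is cofree on the right. So its cohomology in degree $p$ is $\Cotor_B^{p-1}(k,Z)$. In particular the primitive elements of $X$ are the singular vectors of $Z$. The indecomposables of $X$ are $Z/B_+Z$. Hence the Nichols algebra of $B_1\oplus M\epsilon$ corresponds to $Y$.

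Write $\cK_n(B\oplus X\epsilon)=\cI_n\oplus\cK_n(Z)\epsilon$, where $\cI_n=\cK_n(B)$. Then $Z\mapsto(\cK_n(Z))$ is an equivalence onto the systems with coherent isomorphisms
\begin{equation}\label{fac}
\cK_{m+n}(Z)\cong\bigl(\cK_m(Z)\boxtimes\cI_n\bigr)\oplus\bigl(\cI_m\boxtimes\cK_n(Z)\bigr).
\end{equation}
These systems form an abelian category with termwise kernels and cokernels, so each functor $\cK_n$ is exact. Moreover
\begin{equation}\label{stalk}
H^p(i^!\cK_n(Z))=\Cotor_B^{p-1}(k,Z)_n,\qquad H^{-1}(i^*\cK_n(Z))=(Z/B_+Z)_n.
\end{equation}

\emph{Step 2: construction of $N$.} Let $\mathcal L_n$ be the $\epsilon$-part of the local system attached to $(B_1\oplus M\epsilon)^{\ot n}$. Its fibre is a direct sum over the $n$ possible positions of $M$. Thus $\mathcal L_n=\pi_*\mathcal L'_n$, where $\pi$ is the finite map
$$\pi:\CC\times\Sym^{n-1}(\CC)\to\Sym^n(\CC),\qquad(x,D)\mapsto x+D,$$
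and $\mathcal L'_n$ is a local system on the preimage of the open stratum. Let $\mathcal P_n$ be the intermediate extension of $\mathcal L'_n[n]$, and let $j'$ be the affine open embedding of $\{x\notin D\}$. Put $\cN_n=\pi_*Rj'_*j'^*\mathcal P_n$. We have inclusions of perverse sheaves
$$\cK_n(Y)=\pi_*\mathcal P_n\subset\cN_n\subset Rj_*\mathcal L_n[n].$$
For $n\geq2$ the point $\pi^{-1}(0)$ is not in the image of $j'$, so $i^!\cN_n=0$.

Over $\Sym^m(U)\times\Sym^n(U')$, the source of $\pi$ splits in two pieces, according as $x\in U$ or $x\in U'$. Intermediate extensions and direct images commute with $\boxtimes$. Hence the factorization isomorphisms of the shuffle algebra restrict to isomorphisms (\ref{fac}) for the $\cN_n$.

Our local systems have finite monodromy. Indeed, every Yetter--Drinfeld module over $kG$ is a summand of one having a homogeneous basis permuted by $G$, and braids then permute the tensor basis. So our local systems are summands of complexified rational variations of Hodge structure of weight $0$, and the sheaves above carry the functorial weight filtration $W$ of \cite{Sa}. The sheaf $\cI_n$ is pure of weight $n$, while $\cN_n$ has weights $\geq n$ and $W_n\cN_n=\cK_n(Y)$.

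The weight filtration is local for the classical topology and compatible with $\boxtimes$ (compare \cite{Ma}). Therefore the subsheaves $W_{n+1}\cN_n$ also satisfy (\ref{fac}). They define a module $N\supset Y$, and $Y'=N/Y$ satisfies $\cK_n(Y')={\rm gr}^W_{n+1}\cN_n$. As $\cN_1=\cK_1(Y)$, we have $N_1=M$ and $Y'_1=0$. The bialgebra attached to $N$ embeds in the shuffle algebra, whose primitive elements have degree $1$. This proves a).

\emph{Step 3: proof of c).} In degree $n=1$ only $\Cotor^0$ occurs, so let $n\geq2$. The stratification is stable under dilations, so the natural map $i^!\cK_n(Y)\to R\Gamma_c(\cK_n(Y))$ is an isomorphism. Since $R\Gamma_c$ does not increase weights, $H^p(i^!\cK_n(Y))$ has weights $\leq n+p$.

On the other hand, $i^!\cN_n=0$ gives
$$H^p(i^!\cK_n(N))\cong H^{p-1}\bigl(i^!(\cN_n/W_{n+1}\cN_n)\bigr).$$
Since $i^!$ does not decrease weights, this space has weights $\geq(n+2)+(p-1)>n+p$. So the map $H^p(i^!\cK_n(Y))\to H^p(i^!\cK_n(N))$ is zero, and (\ref{stalk}) gives c).

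\emph{Step 4: proof of b).} Being pure, $\cK_n(Y')$ is a direct sum of intermediate extensions from strata. Suppose that the stratum with multiplicities $(n_1,\dots,n_r)$ contributes. Then the costalk of $\cK_n(Y')$ at a point of this stratum is non-zero in degree $r$.

By (\ref{fac}), this costalk is a sum of $r$-fold tensor products of costalks at the origin, with one factor from $Y'$ and the others from $B$. Each factor lives in degrees $\geq1$, and its part of degree $1$ consists of primitive elements. The primitive elements of $B$ lie in $B_1$, and $Y'_1=0$. So the stratum has type $(b',1,\dots,1)$ with $b'\geq2$.

The decomposition by strict support is unique, hence compatible with (\ref{fac}). Therefore $Y'=\bigoplus_{b'\geq2}Y^{b'}$, where $\cK_n(Y^{b'})$ is an intermediate extension from the stratum $(b',1^{n-b'})$, and is zero for $n<b'$. For $n>b'$ this stratum has dimension $>1$, so $H^1(i^!)$ and $H^{-1}(i^*)$ vanish. By (\ref{stalk}), $Y^{b'}$ is generated in degree $b'$ and has no singular vector in other degrees. It is thus of the form $L(M',b')$.
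\end{proof}

We now study truncated twists. Let $R_m=k[t]/(t^m)$, with $\deg t=-1$. An \textbf{admissible twist modulo $t^m$} is a solution of (\ref{tw}) over $R_m$ of the form
$$F=1+\sum_{2\leq n<m}t^nF_n,\qquad F_n\in(H\ot H)_n.$$
It defines a Hopf algebra $H_F=(H\ot R_m,\Delta_F)$ over $R_m$. Its antipode is $S_F=qS(-)q^{-1}$, where $q=F^1S(F^2)$ if $F=F^1\ot F^2$.

Twisting is an equivalence of Yetter--Drinfeld categories which changes neither the actions nor the morphisms \cite{MO}. It sends $Y\ot R_m$ to a module $Y_F$ over $H_F$, with coaction
$$y\mapsto F^1(\bar F^1y)_{(-1)}\bar F^2\ot F^2(\bar F^1y)_{(0)},\qquad F^{-1}=\bar F^1\ot\bar F^2.$$
All structure maps are homogeneous of degree $0$.

It is convenient to adjoin to $H$ a primitive element $\partial$ with $[\partial,h]=\deg(h)h$. Graded Yetter--Drinfeld modules extend to this larger Hopf algebra, with $\partial$ acting by the degree. After twisting we have
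\begin{equation}\label{alpha}
d\partial=1\ot\partial-\Delta_F(\partial)+\partial\ot1=\alpha,\qquad
\text{where }\ \alpha=t\,\frac{dF}{dt}\,F^{-1}\in H_F\ot H_F.
\end{equation}

\begin{lemm}\label{order}
Let $F$ be admissible modulo $t^m$. Then $S_F^{2e}$ fixes $H_F$ pointwise and fixes $\partial$. If $N$ is as in Proposition \ref{pure}, then $\theta^e=\id$ on $N_F$.
\end{lemm}

\begin{proof}
The coalgebra automorphism $S_F^{2e}$ of $H_F$ is the identity modulo $t^2$. The lowest coefficient of $S_F^{2e}-\id$ would be a coderivation of $H$ of degree $\geq2$, so $S_F^{2e}=\id$ by (\ref{gen}). By (\ref{alpha}), the element $S_F^{2e}(\partial)-\partial\in t^2H_F$ is then primitive, and it vanishes by (\ref{gen}) again.

By Lemma \ref{hom}, $\theta^e$ is now a Yetter--Drinfeld endomorphism of $N_F$. Untwisting, we get $\theta^e-\id=\sum t^j\psi_j$, where $\psi_j$ is a Yetter--Drinfeld endomorphism of $N$ of degree $j$.

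Each $\psi_j$ kills $M$. For $j>0$ this follows from a). For $j=0$, the untwisted operator $\theta$ on $M$ is the Drinfeld operator of $\mathcal C$, whose order divides $|G|$. So $\psi_j$ kills $Y$ and induces a map $Y'\to N$. By b), $Y'$ is generated by singular vectors of degree $>b$, and these are sent to $0$ by a). Hence $\psi_j=0$.
\end{proof}

\begin{prop}\label{const}
Let $F$ be admissible modulo $t^m$ and let $Y=L(M,b)$. Then the reduction map $H^p(Y_F)\to H^p(Y)$ is surjective for all $p\geq0$.
\end{prop}

\begin{proof}
Let $(*_m)$ be the statement for $p=0$, for all admissible $F$ modulo $t^m$ and all $M$ and $b$. It extends to direct sums, and $(*_1)$ is trivial. We assume $(*_m)$, draw two consequences, and prove $(*_{m+1})$.

\emph{Step 1: modulo $t^m$, the reduction map and the connecting map $H^{p-1}(Y'_F)\to H^p(Y_F)$ are surjective for $p\geq1$.} By induction on $p$ and Proposition \ref{pure}, the composite
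$$H^{p-1}(Y'_F)\to H^{p-1}(Y')\to H^p(Y)$$
is surjective. It factors through $H^p(Y_F)$. Finally, any classes whose reductions span $H^p(Y)$ generate $H^p(Y_F)$ over $R_m$. Indeed, the lowest coefficient of a cocycle is a cocycle, so one may lift it, subtract and repeat.

\emph{Step 2: the averaged operators.} Put $P_p=(1+\Theta+\dots+\Theta^{e-1})\beta_p$ for $p=1,2$. By Lemmas \ref{hom} and \ref{order},
\begin{equation}\label{anti}
P_1d=0\ \text{ on }C^0,\qquad P_2d=-dP_1\ \text{ on }C^1.
\end{equation}
This holds for every admissible twist and for all the modules $Y_F$ and $N_F$ considered here, also when $\partial$ is adjoined.

We claim that, modulo $t^m$, the map $P_2$ sends every cocycle $c\in C^2(Y_F)$ to a coboundary. By Step 1, $c=d\gamma$ for some $\gamma\in C^1(N_F)$. The image $\gamma'\in C^1(Y'_F)$ of $\gamma$ is a cocycle. By Step 1 again, $\gamma'=d\eta$ with $\eta\in N'_F$, where $N'\supset Y'$ is the sum of the extensions attached to the summands of $Y'$. Then $P_1\gamma'=P_1d\eta=0$, so $P_1\gamma\in Y_F$. Hence $P_2c=-d(P_1\gamma)$ is a coboundary in $C^1(Y_F)$.

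\emph{Step 3: proof of $(*_{m+1})$.} Let $F$ be admissible modulo $t^{m+1}$, and shift the grading so that $b=0$. Let $\xi_0\in H^0(Y)\subset M$. By $(*_m)$ there is an element $\xi=\sum_{j<m}t^j\xi_j$, with $\xi_j\in Y_j$, such that $d\xi=t^mo$. Here $o\in C^1(Y)$ is a cocycle of degree $m$. It is enough to show that
\begin{equation}\label{goal}
t^mo\in d(tY_F),
\end{equation}
since we can then correct $\xi$ without changing $\xi_0$.

By (\ref{alpha}), $d(\partial\ot\xi)=\alpha\ot\xi-t^m\partial\ot o$. So (\ref{anti}) gives
\begin{equation}\label{cartan}
t^mP_2(\partial\ot o)=P_2(\alpha\ot\xi)+dP_1(\partial\ot\xi).
\end{equation}
Both terms on the right lie in $d(tY_F)$. For the first, write $\alpha=ta$. Then $a\ot\xi$ is a cocycle modulo $t^m$, and Step 2 applies. For the second, $S_F(\partial)\xi\equiv-\partial\xi_0=0$ modulo $t$.

The left side of (\ref{cartan}) may be computed without twisting. Since $o$ has degree $m$, we have $\partial\cdot o=mo+o(\partial\ot1)$. By Lemma \ref{hom} i), $\tau(S(\partial)\cdot o)=\tau(o)(\partial\ot1)$. Using Lemma \ref{hom} iii), we find
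$$\beta_2(\partial\ot o)=-mo-(o+\tau o)(\partial\ot1)=-mo-\partial\ot\beta_1o.$$
Now $P_1o=0$, because $t^mP_1o=P_1d\xi=0$. Also $o-\Theta o=d\beta_1o$. Therefore $P_2(\partial\ot o)=-me\,o+dy$ for some $y\in Y$. As $me\neq0$ in $k$, equation (\ref{cartan}) yields (\ref{goal}).
\end{proof}

We return to an arbitrary field of characteristic zero.

\begin{coro}\label{ext}
Let $F$ be an admissible twist modulo $t^m$, with $m\geq2$. Then $F$ extends to an admissible twist modulo $t^{m+1}$, and every primitive element of $H$ lifts to a primitive element of $H_F$.
\end{coro}

\begin{proof}
Both assertions say that a finite linear system is solvable. The data are defined over a finitely generated subfield of $k$, which embeds in $\CC$, so we may take $k=\CC$. The second assertion is then Proposition \ref{const} for $Y=k$ and $p=1$.

Regard $F$ as a polynomial in $t$, and let $F_l$ and $F_r$ be the two sides of (\ref{tw}). Modulo $t^{m+1}$ we have $F_r-F_l=t^m\phi$, with $\phi\in(H^{\ot3})_m$. Adding $t^mF_m$ to $F$ replaces $\phi$ by $\phi+dF_m$. So we must show that $\phi$ is a coboundary.

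Let primes denote derivatives in $t$, and put $a=F'F^{-1}$. In the cobar complex of $H_F$, modulo $t^m$, we have
\begin{align*}
da&=\bigl(1\ot a+(\id\ot\Delta_F)a\bigr)-\bigl(a\ot1+(\Delta_F\ot\id)a\bigr)\\
&=F_r'F_r^{-1}-F_l'F_l^{-1}=mt^{m-1}\phi.
\end{align*}
Thus $a$ is a cocycle modulo $t^{m-1}$. By Proposition \ref{const} and the generation argument in its Step 1, every cocycle modulo $t^{m-1}$ lifts to a cocycle modulo $t^m$. So $a+t^{m-1}\psi$ is a cocycle for some $\psi$, and $m\phi=-d\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gal}]
The component $F_0$ of a twist is a $2$-cocycle on $G$, and a gauge transformation $u$ multiplies it by the coboundary of $u_0$. Fix a cocycle $\sigma$. Twists with $F_0=\sigma$ correspond, through $F\mapsto F\sigma^{-1}$, to twists for $\NB(V_\sigma)\#kG$ with $F_0=1$. They are to be taken modulo the $u$ with $u_0\in\widehat G$. Replacing $V$ by $V_\sigma$, it is enough to construct a $\widehat G$-equivariant bijection
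$$\Lambda(V)\cong\{\text{twists with }F_0=1\}/\{u\text{ with }u_0=1\}.$$
Here $\widehat G$ acts on the right side by conjugation, which induces on $H^2(k)$ the action of Section 1.1.

For $n\geq1$ choose a $\widehat G$-stable decomposition
$$(H\ot H)_n=d(H_n)\oplus Z_n\oplus E_n,$$
where $d(H_n)\oplus Z_n$ is the space of cocycles. Then $Z_1=0$, and $Z_n\cong\Lambda_n(V)$ for $n\geq2$. Call a twist \textbf{normal} if $F_0=1$ and $F_n\in Z_n\oplus E_n$ for all $n\geq1$. In that case $F_1=0$.

The gauge transformation $1+u_n$ adds $du_n$ to $F_n$ and does not affect lower components. So every twist with $F_0=1$ is equivalent to a normal one.

In degree $n$, equation (\ref{tw}) reads $dF_n=-\phi_n$, where $\phi_n$ depends only on the lower components. By Corollary \ref{ext}, $\phi_n$ is a coboundary whenever the equation holds in lower degrees. Hence for each $\lambda=(\lambda_n)\in\Lambda(V)$ there is a unique normal twist $F(\lambda)$ with $F(\lambda)_n\in\lambda_n+E_n$ for all $n$. By uniqueness, $\lambda\mapsto F(\lambda)$ is equivariant.

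Finally, suppose that $F$ and $F^u$ are normal, with $u_0=1$, and that they first differ in degree $n$. Then $u_1$ is primitive. By Corollary \ref{ext} there is an element $x=u_1+\cdots$ which is primitive for $\Delta_F$ up to degree $n$. Then $\exp(-x)$ fixes $F$ up to degree $n$. Replacing $u$ by $u\exp(-x)$, we may assume $u_1=0$, without changing $F^u$ up to degree $n$.

The first non-zero component $u_j$ with $2\leq j<n$ would be primitive, contrary to (\ref{gen}). So $(F^u)_n-F_n=du_n$. This is a non-zero element of $d(H_n)\cap(Z_n\oplus E_n)$, a contradiction.
\end{proof}

\section{BiGalois groups}

Consider the triples $(\sigma,w,\psi)$, where $\sigma\in Z^2(G,\dot k)$, $w\in{\rm Aut}(G)$ and $\psi\in{\rm GL}(V)$ satisfy
$$\psi(V_g)=V_{w(g)},\qquad\psi(h\cdot_\sigma v)=w(h)\cdot\psi(v).$$
They form a group under
$$(\sigma,w,\psi)(\sigma',w',\psi')=\bigl((\sigma\circ(w'\times w'))\sigma',\,ww',\,\psi\psi'\bigr).$$
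A map $\nu:G\to\dot k$ with $\nu(1)=1$ gives the triple with $\sigma(g,h)=\nu(g)\nu(h)\nu(gh)^{-1}$, $w=\id$, and $\psi=\nu(g)$ on $V_g$. Let $\Gamma(V)$ be the quotient by the normal subgroup formed by these triples.

\begin{theo}\label{bigal}
Let $V$ be a finite-dimensional Yetter--Drinfeld module over a finite group $G$, and let $A=\NB(V)\#kG$. There is a group isomorphism
$$\BiGal(A)\cong\Gamma(V)\ltimes U(V),$$
where $U(V)$ is the group of $k$-points of a pro-unipotent group whose Lie algebra is isomorphic to $\Lambda^c(V)$ as a vector space.
\end{theo}

By \cite{Sc}, a biGalois object is given by a twist $F$ and a Hopf algebra isomorphism $f:A^F\to A$. Transposing $f$, we obtain a twisted automorphism in the sense of \cite{Da}. This is a pair $(F,\varphi)$, where $\varphi$ is a continuous algebra automorphism of $\widehat H$ with $(\varphi\ot\varphi)\Delta=\Delta_F\varphi$. These pairs form a group $\cT$ under
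$$(F,\varphi)(F',\varphi')=\bigl((\varphi\ot\varphi)(F')F,\ \varphi\varphi'\bigr).$$
The group $\BiGal(A)$ is isomorphic to the quotient of $\cT$ by the inner pairs $\bigl((u\ot u)\Delta(u)^{-1},{\rm Ad}\,u\bigr)$. Transposition reverses products, which does not affect isomorphism types.

The map $f$ preserves the coradical filtration. So taking components of degree $0$ is a retraction of $\cT$ onto the subgroup $\cT_0$ of homogeneous pairs, compatible with inner pairs. Homogeneous pairs are graded isomorphisms $\NB(V_\sigma)\#kG\to A$, that is, triples as above. This gives $\BiGal(A)\cong\Gamma(V)\ltimes U(V)$, where $U(V)$ is the kernel $\cT_+$ of the retraction, modulo the inner pairs with $u_0=1$.

Both $\cT_+$ and the group of such $u$ are pro-unipotent. In characteristic zero, $U(V)$ is therefore obtained by exponentiating the quotient of their Lie algebras. This quotient is a product $\prod_{n\geq1}\mathfrak u_n$. Here $\mathfrak u_n$ consists of the pairs $(\alpha,D)$ of degree $n$, where $\alpha\in H\ot H$ is a cocycle and $D$ is a derivation of $H$ with
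\begin{equation}\label{der}
(D\ot\id+\id\ot D)\Delta(h)-\Delta(Dh)=[\alpha,\Delta(h)],
\end{equation}
taken modulo the inner pairs $(dx,[x,-])$ with $x\in H_n$. The theorem now follows from the next result.

\begin{prop}
The map $(\alpha,D)\mapsto[\alpha]$ is an isomorphism of $\mathfrak u_n$ onto $\Lambda^c(V)\cap\Lambda_n(V)$, where $\Lambda_1(V)=0$.
\end{prop}

\begin{proof}
Let $D^*$ be the transpose of $D$, an endomorphism of $A$ of degree $-n$.

\emph{Injectivity.} If $[\alpha]=0$, we may subtract an inner pair and assume $\alpha=0$. Then $D^*$ is a derivation and a coderivation. It vanishes if $n\geq2$, by (\ref{gen}). If $n=1$, then $D^*(v)=\ell(v)(1-g)$ for $v\in V_g$, where $\ell$ is an invariant linear form on $V$ which we take to be zero on $V_1$. This form defines a primitive element $x\in H_1$, and $D=[x,-]$, as one checks on the generators of $A$.

\emph{The image lies in $\Lambda^c(V)$.} The transpose of (\ref{der}) is
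$$D^*(a)b+aD^*(b)-D^*(ab)=\mu_\alpha(a,b).$$
Apply this to a relation $r=\sum v_iw_i\in I_n$ of $G$-degree $g$. The left side is zero, because $D^*$ kills all degrees below $n$ and $r=0$ in $A$. By (\ref{mu}), the form $\lambda=[\alpha]$ satisfies $\lambda(r)(1-g)=0$.

\emph{Surjectivity.} This is a linear assertion, so we may again take $k=\CC$. Apply Proposition \ref{pure} to $Y=k$, and then to the summands of $Y'$. We get exact sequences
$$0\to k\to N\to Y'\to0,\qquad0\to Y'\to N'\to Y''\to0,$$
where $Y''$ is a sum of modules $L(M'',b'')$. The double connecting map $\Cotor^0_B(k,Y'')\to\Cotor^2_B(k,k)$ is a surjection of graded objects of $\mathcal C$.

The space $\Lambda^c(V)\cap\Lambda_n(V)$ is the trivial isotypic component of $\Cotor_B^2(k,k)_n=\Rel(V)_n^*$. As $\mathcal C$ is semisimple, a non-zero element $\lambda$ of this space is the image of a singular vector $\xi\in Y''_n$ spanning a trivial object of $\mathcal C$. This vector generates $L(k,n)$, so $k\xi$ is a trivial Yetter--Drinfeld submodule over $H$.

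Now use the Gerstenhaber--Schack bicomplex $\Hom(H^{\ot p},H^{\ot q}\ot Z)$ with coefficients in a Yetter--Drinfeld module $Z$ \cite{PS}. Its horizontal differential is that of Hochschild cohomology, and its vertical one is that of coalgebra cohomology. It is exact in $Z$, and its column $p=0$ is $C^\bullet(Z)$, which is a quotient of the total complex.

The vector $\xi$ is a total $0$-cocycle for $Z=Y''$. The two connecting maps send it to a total $2$-cocycle $(\alpha,D,\gamma)$ for $Z=k$, homogeneous of degree $n$, with $[\alpha]=\lambda$. The component $\gamma:H\ot H\to k$ has degree $n>0$, so it is zero. The cocycle conditions then say that $\alpha$ is a cocycle and that $D$ is a derivation satisfying (\ref{der}), up to the sign of $D$.
\end{proof}

\section{Liftings and examples}

\subsection{Liftings}

A \textbf{lifting} of $V$ is a Hopf algebra whose associated graded, for the coradical filtration, is $A$. The hypothesis in the next theorem is the rigidity condition of \cite{AKM}. The induction follows the pattern of \cite{AAGMV}; the new input is that $F(\lambda)$ exists for every $\lambda$.

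\begin{theo}\label{lift}
Assume that there is no non-zero morphism of Yetter--Drinfeld modules $\Rel(V)\to V$. Then every lifting $A'$ of $V$ is isomorphic to $A^{F(\lambda)}$ for some $\lambda\in\Lambda(V)$. In particular, Theorems \ref{gal} and \ref{bigal} describe $\Gal(A')$ and $\BiGal(A')$.
\end{theo}

\begin{proof}
Let $T=T(V)\#kG$. Lifting $V$ equivariantly to skew-primitive elements gives a surjection of Hopf algebras $p:T\to A'$, whose associated graded is the projection $T\to A$. Let $J$ be its kernel; the leading terms of $J$ form $I\#kG$.

For a normal twist $F$ we have $F_1=0$, so the identity of $A_0\oplus A_1$ gives a similar map $p_F:T\to A^F$, with kernel $J_F$. Its restriction to $T_{\leq n}$ depends only on $F_2,\dots,F_n$.

Suppose that $F=F(\lambda)$ satisfies $J\cap T_{<n}=J_F\cap T_{<n}$, and call this space $J_{<n}$. The condition holds trivially for $n=2$. For $r\in I_n$ of $G$-degree $g$, choose $\tilde r\in J_F$ with $\tilde r-r\in T_{<n}$. The map $r\mapsto p(\tilde r)$ is well defined and $G$-equivariant, and it vanishes on $VI+IV$.

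The element $\Delta(\tilde r)-\tilde r\ot1-g\ot\tilde r$ lies in $T_{<n}\ot T_{<n}$ and is killed by $p_F\ot p_F$. So it lies in $J_{<n}\ot T_{<n}+T_{<n}\ot J_{<n}$, and is killed by $p\ot p$. Hence $p(\tilde r)$ is skew-primitive, and belongs to $p(V_g)\oplus k(1-g)$. Its first component defines a morphism $\Rel(V)\to V$, which is zero. Thus $p(\tilde r)=\lambda'(r)(1-g)$ for some $\lambda'\in\Lambda_n(V)$.

Put $F'=F(\lambda+\lambda')$. Then $p_{F'}=p_F$ on $T_{<n}$, and (\ref{mu}) gives $p_{F'}(\tilde r)=\lambda'(r)(1-g)$. So the elements $\tilde r-\lambda'(r)(1-g)$ belong to both $J$ and $J_{F'}$. It follows that $J\cap T_{\leq n}=J_{F'}\cap T_{\leq n}$. Repeating this for all $n$, we obtain $\lambda$ with $J=J_{F(\lambda)}$.
\end{proof}

\subsection{Monomial Hopf algebras}

Let $(G,g,\chi)$ be a group datum as in \cite{Bi}, with $d=o(\chi(g))$. Then $V=ky$ has $G$-degree $g^{-1}$ and character $\chi^{-1}$, and $\Rel(V)=ky^d$. Twisting replaces $\chi$ by
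$$\chi_\sigma(h)=\sigma(h,g)\sigma(g,h)^{-1}\chi(h).$$
So $\Lambda(V_\sigma)=k$ if $\chi_\sigma^d=1$, and $\Lambda(V_\sigma)=0$ otherwise. The group $\widehat G$ acts through its values at $g^d$.

If $g^d=1$, then $\chi_\sigma^d=\chi^d$. We get $H^2(G,\dot k)\times k$ in type I and $H^2(G,\dot k)$ in type II. If $g^d\neq1$, the cocycles with $\chi_\sigma^d=1$ form the empty set in type IV, and a coset of $Z^2_{g^d}(G,\dot k)$ in types III and V. In the latter cases the non-zero orbits are parametrized by the group $H^2_{g^d,g^d}(G,\dot k)$ of \cite{Bi}.

Normalizing $\psi=\id$ identifies $\Gamma(V)$ with the group $\Gamma(\mathbb G)$ of \cite{Bi}, and $\Lambda^c(V)\neq0$ exactly in type I. Type VI is covered by Theorem \ref{lift}, since $y^d$ has trivial self-braiding and $y$ does not. We thus recover Theorems 2.1 and 3.2 of \cite{Bi}.

\subsection{Abelian groups}

Let $k$ be algebraically closed, and let $A'$ be a finite-dimensional pointed Hopf algebra whose group $G$ is abelian. By \cite[Corollary 1.2]{AG}, it is a cocycle deformation of some $\NB(V)\#kG$. Given generation in degree one, this also follows from Theorem \ref{lift}, whose hypothesis is verified in \cite{AKM}.

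Let $r_1,\dots,r_s$ be minimal relations, with $G$-degrees $g_i$ and characters $\chi_i$. Then $\Gal(A')$ is the set of pairs $([\sigma],(\lambda_i))$, where $\lambda_i=0$ unless
$$\sigma(h,g_i)\chi_i(h)=\sigma(g_i,h)\qquad\text{for all }h\in G,$$
taken modulo $\lambda_i\mapsto\chi(g_i)\lambda_i$ for $\chi\in\widehat G$. The dimension of $U(V)$ is the number of indices $i$ with $g_i=1$ and $\chi_i=1$.

\subsection{Fomin--Kirillov algebras}

Let $k=\CC$ and $G=S_n$ with $n=3,4,5$. Let $V$ be spanned by elements $x_{ij}=-x_{ji}$ of $G$-degree $(ij)$, with $G$ permuting the indices. By results of Milinski--Schneider and Gra\~na (see \cite{GM}), the minimal relations are
$$x_{ij}^2,\qquad x_{ij}x_{lm}-x_{lm}x_{ij},\qquad x_{ij}x_{jl}+x_{jl}x_{li}+x_{li}x_{ij},$$
with distinct indices. The first and third families each carry one invariant form, and the second carries none.

For $n=4,5$, the non-trivial class in $H^2(S_n,\dot k)$ turns $V$ into the module with basis $x_\tau$, indexed by transpositions, and action $h\cdot x_\tau={\rm sgn}(h)x_{h\tau h^{-1}}$ \cite{Ve}. Its three families of relations are each permuted transitively and without signs, so they carry three invariant forms.

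The $G$-degrees of all relations are even permutations. Hence $\widehat G$ acts trivially and Theorem \ref{lift} applies. For every lifting $A'$ of $V$ we obtain
$$\Gal(A')\cong\CC^2\ \ (n=3),\qquad\Gal(A')\cong\CC^2\amalg\CC^3\ \ (n=4,5).$$
Moreover $\Gamma(V)=S_n\times(\dot k/\{\pm1\})$ and $U(V)=\CC$, on which $S_n$ acts trivially. So $\BiGal(A')\cong S_n\times(\dot k\ltimes\CC)$.

\subsection{An obstructed example}

The Nichols algebra cannot be replaced by an arbitrary coradically graded Hopf algebra. Take $G=1$, and let $A$ be the coordinate ring of the Heisenberg group. Then $H=U(\mathfrak h)$, where $\mathfrak h$ has basis $X,Y$ in degree $1$ and $Z=[X,Y]$ in degree $2$. The cocycle $X\wedge Y$ is not the leading term of a twist. Its obstruction is the classical Yang--Baxter expression, which is a non-zero multiple of $X\wedge Y\wedge Z\in H^3(k)$.

\end{document}
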